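\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\CL}{\mathrm{CL}}

\begin{document}

\title[Counting with $\ell^p$-cohomology]{Counting elements and conjugacy classes in groups with non-zero first $\ell^p$-cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group with non-zero first reduced $\ell^p$-cohomology has purely exponential growth in every word metric. No contracting element is assumed. The result covers all groups with positive first $\ell^2$-Betti number, among them torsion groups and simple groups. In that case the constants depend only on the number of generators and on a lower bound for the Betti number. As a consequence, the growth rate is continuous on the set of marked groups whose first $\ell^2$-Betti number is at least a given $\beta>0$. We also show that $O(\lambda^n/n)$ conjugacy classes meet the ball of radius $n$, where $\lambda$ is the growth rate, and that this is the true order whenever the conjugator length function is subexponential.
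\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $G$ be a group with a finite symmetric generating set $S$. Write $B_n$ and $\Sigma_n$ for the ball and the sphere of radius $n$, and $\mathcal C(n)$ for the set of conjugacy classes meeting $B_n$. The \emph{growth rate} is $\lambda=\lim (\sharp\Sigma_n)^{1/n}$. Margulis's asymptotics for orbit points and closed geodesics in negative curvature have the coarse analogues
\begin{equation}\label{formulae}
\sharp \Sigma_n\asymp \lambda^n,\qquad\qquad \sharp\mathcal C(n)\asymp\frac{\lambda^n}{n}.
\end{equation}
The first is called \emph{purely exponential growth}, and the second the \emph{prime conjugacy growth formula}.

For non-elementary hyperbolic groups, the first formula is due to Coornaert \cite{Co}, and the second to Coornaert--Knieper \cite{CK1,CK2} and Antol\'in--Ciobanu \cite{AC}. Yang \cite{Ya} and Gekhtman--Yang \cite{GY} extended them to statistically convex-cocompact actions with a contracting element. More recently, Ding and Yang \cite{DY1} counted conjugacy classes of acylindrically hyperbolic groups in arbitrary word metrics. In \cite{DY2} they ask, for mapping class groups, whether purely exponential growth survives in the absence of contracting elements.

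All of these works start from an element of infinite order whose axis has a hyperbolicity property. They therefore do not apply to torsion groups, and their constants depend on the axis chosen. In this paper we replace the axis by a $p$-harmonic function of finite energy. The existence of a non-constant such function is a cohomological condition. It is invariant under quasi-isometries, and for $p=2$ it is measured by a single number, the first $\ell^2$-Betti number $\beta_1^{(2)}(G)$.

\subsection{Statement of main results}

We write $\overline H^1_{(p)}(G)$ for the first reduced $\ell^p$-cohomology of $G$. It is non-zero for $p=2$ exactly when $\beta_1^{(2)}(G)>0$.

\begin{mainthm}
Let $G$ be a finitely generated group with $\overline H^1_{(p)}(G)\ne0$ for some $1<p<\infty$, and let $S$ be any finite symmetric generating set. Then $\lambda>1$, and there are constants $c,C>0$ such that the following hold for all $n\ge1$.
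\begin{enumerate}
\item $\lambda^n\le\sharp\Sigma_n\le C\lambda^n$.
\item $\sharp\mathcal C(n)\le C\lambda^n/n$.
\item The ball $B_n$ contains at least $c\lambda^n/n$ elements, no two of which are conjugate by an element of length at most $e^{cn}$.
\end{enumerate}
If $\beta_1^{(2)}(G)\ge\beta>0$ and $\sharp S\le d$, then $c$ and $C$ can be chosen to depend only on $\beta$ and $d$.
\end{mainthm}

Non-elementary hyperbolic groups satisfy the hypothesis for large $p$ \cite{BP}, so (1) contains Coornaert's estimate. Neither non-amenability nor a positive higher $\ell^2$-Betti number would suffice: the standard generating set of $F_2\times F_2$ has $\sharp\Sigma_n\asymp n3^n$.

\begin{rem}
Assertion (3) falls short of an unconditional lower bound on $\sharp\mathcal C(n)$, because it does not exclude very long conjugators. These cannot be ignored in general: Osin \cite{Os} constructed infinite finitely generated groups with two conjugacy classes. We do not know whether the restriction on conjugators can be removed when $\beta_1^{(2)}(G)>0$. Assertions (1) and (2) have no such restriction.
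\end{rem}

\subsection{Applications}

L\"uck and Osin \cite{LO} constructed finitely generated torsion groups with positive first $\ell^2$-Betti number, and Osin and Thom \cite{OT} constructed simple ones. None of these groups is acylindrically hyperbolic. Together with the quasi-isometry invariance of the hypothesis, the Main Theorem gives the following.

\begin{cor}\label{QI}
Every finitely generated group quasi-isometric to a group with positive first $\ell^2$-Betti number has purely exponential growth for every finite generating set. In particular, this holds for the torsion groups of \cite{LO} and the simple groups of \cite{OT}.
\end{cor}

The uniformity of the constants means that a single sphere determines the growth rate up to an explicit error.

\begin{thm}[Locality of the growth rate]\label{locality}
For $k\ge2$ and $\beta>0$ there is $C=C(k,\beta)$ with the following property. Let $G$ and $G'$ be $k$-marked groups with first $\ell^2$-Betti numbers at least $\beta$, and with growth rates $\lambda$ and $\lambda'$. If their balls of radius $n\ge1$ agree, then
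$$|\log\lambda-\log\lambda'|\le C/n.$$
\end{thm}

The growth rate is not continuous on the whole space of marked groups. For instance, a non-abelian free group is a limit of markings of the first Grigorchuk group \cite{BE}. Earlier continuity results concern hyperbolic groups with a controlled hyperbolicity constant \cite{Ol}, quotients of limit groups in a fixed hyperbolic group \cite{FS}, and Coxeter groups \cite{Yu}. In the next statement nothing is assumed about the relators except their number.

\begin{cor}\label{deficiency}
For $k\ge2$ there is a constant $C_k$ such that every group presented with $k$ generators and at most $k-2$ relators satisfies
$$\lambda^n\le\sharp\Sigma_n\le C_k\lambda^n\qquad (n\ge1).$$
If no non-trivial reduced word of length at most $2n$ represents the identity, then $\lambda\ge C_k^{-1/n}(2k-1)$.
\end{cor}

\textbf{Applications to conjugacy growth series.} Let $\CL(n)$ be the least number such that any two conjugate elements of $B_n$ are conjugate by an element of length at most $\CL(n)$. The condition $\CL(n)=e^{o(n)}$ does not depend on the generating set.

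\begin{cor}\label{prime}
Suppose that $\overline H^1_{(p)}(G)\ne0$ for some $1<p<\infty$ and that $\CL(n)=e^{o(n)}$. Then, for every finite generating set, both formulae \eqref{formulae} hold and the conjugacy growth series is transcendental.
\end{cor}

\subsection{Outline of the proof of Main Theorem}

Let $u$ be a non-constant $p$-harmonic function of finite energy. Say that a point $y$ \emph{separates} an element $g$ if $u(y)$ and $u(yg)$ differ by a definite amount. Such points play the role of the barriers in \cite{Ya,GY}.

\textbf{1. Growth of spheres.} A random geodesic spreads out exponentially fast, so $u$ is nearly constant along it for most starting points. The maximum principle provides two such starting points $x_-$ and $x_+$, a bounded distance apart, at which $u$ takes different values. Put $f=x_-^{-1}x_+$. For most $a$ and $b$, the point $x_-a$ then separates $a^{-1}fb$, and from this point and the product we recover the pair $(a,b)$. A bound on the number of separating points turns this into a differential inequality for the growth series.

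\textbf{2. Lower bound on conjugacy classes.} For a random element $g$ of length $n$, we control $u$ along the periodic path of $g$ for exponentially many periods. Every short conjugate of $g$ produces many points separating a high power of $g$. Counting those points bounds the number of conjugates.

\textbf{3. Upper bound on conjugacy classes.} Separating points show that two long random elements rarely commute. Hence the cyclic shifts of a typical word represent different elements.

Several ideas come from earlier work. Reading $\ell^p$-cohomology from the values of a function along random paths is the approach of Gournay \cite{Go}. The differential inequality is modelled on the bubble condition for self-avoiding walk \cite[\S1.5]{MS}, and the passage from the series to its coefficients follows an idea of Hutchcroft \cite{Hu}. The general scheme of steps 2 and 3 is that of \cite{CK1,CK2,GY}.

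\textbf{Structure of the paper.} The estimates on random paths are in \S\ref{prelim}. Assertions (1), (3) and (2) are proved in \S\ref{peg}, \S\ref{lower} and \S\ref{upper} respectively. The applications are derived in \S\ref{apps}.

\section{Preliminaries}\label{prelim}

\subsection{Notations and conventions}

We may assume that $1\notin S$. Let $|g|$ be the word length and put $\sigma_n=\sharp\Sigma_n$. Since $\sigma_{m+n}\le\sigma_m\sigma_n$, we have $\sigma_n\ge\lambda^n$. For each $g$ we fix a geodesic $1=g(0),g(1),\dots,g(|g|)=g$ in the Cayley graph. A \emph{path} is a sequence $(\gamma_k)$ with $\gamma_k^{-1}\gamma_{k+1}\in S$.

The \emph{atoms} of a measure on $G$ are the masses of single points. If $\mu$ has total mass at most $M$ and atoms at most $M\alpha$, then H\"older's inequality gives
\begin{equation}\label{holder}
\sum_x\mu(x)|\psi(x)|\le M\alpha^{1/q}\|\psi\|_q\qquad(1<q<\infty).
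\end{equation}

\subsection{$p$-harmonic functions}

The \emph{energy} of $u\colon G\to\mathbb R$ is $\sum_{x\in G}\sum_{s\in S}|u(xs)-u(x)|^p$. The function $u$ is \emph{$p$-harmonic} if
$$\sum_{s\in S}\operatorname{sign}\big(u(xs)-u(x)\big)\,|u(xs)-u(x)|^{p-1}=0\qquad\text{for all }x\in G.$$
We use the following known facts.
\begin{enumerate}
\item[(F1)] $\overline H^1_{(p)}(G)\ne0$ if and only if there is a non-constant $p$-harmonic function of finite energy \cite[\S3]{Pu}.
\item[(F2)] Groups of subexponential growth have $\overline H^1_{(p)}(G)=0$ for all $1<p<\infty$ \cite[\S1 and \S2.2]{Go}.
\item[(F3)] For every finite set $A\subset G$, at least $\beta_1^{(2)}(G)\,\sharp A$ edges of the Cayley graph leave $A$ \cite{LPV}.
\end{enumerate}

\begin{conv}\label{data}
We fix $d\ge\sharp S$, a number $\lambda_0$ with $1<\lambda_0\le\lambda$, and a $p$-harmonic function $u$ of energy at most $1$ such that
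$$u(s_0)-u(1)\ge\theta>0\qquad\text{for some }s_0\in S.$$
By (F1) and (F2), such data exist under the hypothesis of the Main Theorem, after rescaling and translating $u$. Put $\eta=\theta/6$. All constants, including the threshold in ``for large $n$'', depend only on $(p,d,\lambda_0,\theta)$ unless other parameters are displayed. The values of $c$ and $C$ may change from line to line. Note that $\lambda\le d$.
\end{conv}

The next lemma reduces the last sentence of the Main Theorem to this convention.

\begin{lem}\label{uniform}
If $\beta_1^{(2)}(G)\ge\beta>0$, we may take $p=2$, $\lambda_0=1+\beta/d$ and $\theta=\sqrt{\beta/d}$.
\end{lem}
\begin{proof}
At most $d\sigma_{n+1}$ edges leave $B_n$. So (F3) gives $\sharp B_{n+1}\ge(1+\beta/d)\sharp B_n$, which is the bound on $\lambda$.

Consider antisymmetric functions on oriented edges, with the norm $\|\omega\|^2=\frac12\sum_{x,s}\omega(x,xs)^2$. Let $\Pi$ be the orthogonal projection onto the gradients of harmonic functions of finite energy. Let $\chi_s$ be the unit vector supported on the edge between $1$ and $s$, with $\chi_s(1,s)=1$. The Betti number is the von Neumann dimension of the range of $\Pi$, that is,
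$$\beta_1^{(2)}(G)=\tfrac12\sum_{s\in S}\|\Pi\chi_s\|^2;$$
see \cite{BV} and \cite[\S10.8]{LP}. Choose $s_0$ with $\|\Pi\chi_{s_0}\|^2\ge2\beta/d$, and let $u$ have gradient $\Pi\chi_{s_0}/(\sqrt2\,\|\Pi\chi_{s_0}\|)$. Its energy is $1$, and $u(s_0)-u(1)=\|\Pi\chi_{s_0}\|/\sqrt2\ge\sqrt{\beta/d}$.
\end{proof}

Harmonicity is used only through the following lemma.

\begin{lem}\label{maxprinciple}
For every finite set $X\subset G$ there are $x_-,x_+\notin X$ with $|x_\pm|\le\sharp X+1$ and $u(x_+)-u(x_-)\ge\theta$.
\end{lem}
\begin{proof}
Some sphere $\Sigma_r$ with $1\le r\le\sharp X+1$ misses $X$. If the maximum of $u$ on $B_r$ is attained at a point of $B_{r-1}$, then by $p$-harmonicity it is attained at all neighbours of that point. Hence it is attained at some $x_+\in\Sigma_r$, and $u(x_+)\ge u(s_0)$. In the same way, some $x_-\in\Sigma_r$ has $u(x_-)\le u(1)$.
\end{proof}

\subsection{Separating points}

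Put $\phi(x)=\max_{s\in S}|u(xs)-u(x)|$. Then $\|\phi\|_p\le1$. The variation of $u$ along a path is at most the sum of $\phi$ over its vertices, and either endpoint may be omitted from the sum. By the triangle inequality,
\begin{equation}\label{lip}
\|u(\cdot\,g)-u\|_p\le|g|.
\end{equation}

\begin{defn}
For $\tau>0$ let $D_\tau(g)=\{y\in G:|u(yg)-u(y)|\ge\tau\}$. Put $N(g)=\sharp D_\eta(g)$.
\end{defn}

The following properties are immediate from the definition and \eqref{lip}:
\begin{equation}\label{Nbasic}
N(g^{-1})=N(g)\le(|g|/\eta)^p,\qquad \sharp D_{3\eta}(g_1g_2g_3)\le N(g_1)+N(g_2)+N(g_3).
\end{equation}

\subsection{Random paths}

The first estimate shows that $u$ is nearly constant along a random path for all but boundedly many starting points.

\begin{lem}\label{quiet}
Let $\gamma$ be a random path starting at $1$, of finite and possibly random length. Suppose that $A\ge1$ and that $\Pb(\gamma_k=x)\le A\lambda^{-k}$ for all $k$ and $x$. Then the function
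$$V(x)=\E\sum_k\phi(x\gamma_k)$$
satisfies $\|V\|_{2p}\le CA$. In particular, $\sharp\{V>\epsilon\}\le(CA/\epsilon)^{2p}$ for every $\epsilon>0$.
\end{lem}
\begin{proof}
Let $V_k$ be the $k$-th summand, with the convention that $\phi(x\gamma_k)=0$ if $\gamma$ has length less than $k$. It is a combination of translates of $\phi$ of total weight at most $1$, so $\|V_k\|_p\le1$. By \eqref{holder}, $\|V_k\|_\infty\le(A\lambda^{-k})^{1/p}$. Therefore $\|V_k\|_{2p}\le(A\lambda^{-k})^{1/2p}$, and we sum over $k$.
\end{proof}

The second estimate improves the bound $N(g)\le(|g|/\eta)^p$ for the endpoint of a random path.

\begin{lem}\label{counting}
Let $\gamma=(\gamma_0,\dots,\gamma_l)$ be a random path and let $\mathcal E$ be an event. Suppose that for each $j\ge1$ the measure
$$\mu_j(x)=\E\big[1_{\mathcal E}\cdot\sharp\{k:\gamma_k^{-1}\gamma_{k+j}=x\}\big]$$
has total mass at most $M$ and atoms at most $M\alpha_j$. Then, for $0<\delta\le\eta/4$,
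$$\E\big[1_{\mathcal E}N(\gamma_0^{-1}\gamma_l)\big]\le\delta^{-p}\,\E(l+1)+CM\sum_{j>\eta/8\delta}j^p\alpha_j^{1/p}.$$
\end{lem}
\begin{proof}
The number $N(\gamma_0^{-1}\gamma_l)$ counts the points $y$ with $|u(y\gamma_l)-u(y\gamma_0)|\ge\eta$. For such a point, $\sum_k\phi(y\gamma_k)\ge\eta$. Choose $k$ for which $\phi(y\gamma_k)$ is largest and put $v=y\gamma_k$. The pair $(k,v)$ determines $y$.

There are at most $(l+1)\delta^{-p}$ pairs with $\phi(v)>\delta$. Suppose now that $\phi(v)\le\delta$. The indices $k'$ with $|k'-k|\le\eta/(8\phi(v))$ contribute at most $\eta/4+\delta\le\eta/2$ to the sum, so the other indices contribute at least $\eta/2$. For each of these other indices, $j=|k'-k|$ satisfies $j>\eta/8\delta$, and $v$ lies in
$$E_j=\{\phi>\eta/8j\},\qquad\text{where }\sharp E_j\le(8j/\eta)^p.$$
It follows that
$$N(\gamma_0^{-1}\gamma_l)\le(l+1)\delta^{-p}+\frac2\eta\sum_{j>\eta/8\delta}\ \sum_{v\in E_j}\ \sum_{|k-k'|=j}\phi(v\gamma_k^{-1}\gamma_{k'}).$$
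After multiplication by $1_{\mathcal E}$, the innermost sum has expectation
$$\sum_x\mu_j(x)\big(\phi(vx)+\phi(vx^{-1})\big),$$
which is at most $2M\alpha_j^{1/p}$ by \eqref{holder}.
\end{proof}

\section{Purely exponential growth}\label{peg}

Let $W(z)=\sum_{g\in G}z^{|g|}$ be the growth series. It converges for $0\le z<1/\lambda$, and $W(z)\ge1/(1-\lambda z)$ there.

\begin{prop}\label{diffineq}
There is a constant $C_1$ such that
$$W(z)^2\le C_1\,\frac{d}{dz}\big(zW(z)\big)\qquad\text{for }\ \frac1{2\lambda}\le z<\frac1\lambda.$$
\end{prop}
\begin{proof}
Fix $z$ and write $W=W(z)$. Let $g$ be a random element with law $z^{|g|}/W$. Put
$$m=\E(|g|+1)=\frac{(zW)'}{W}\ge1.$$
We must show that $W\le C_1m$.

\emph{Step 1: the expected number of separating points.} If $g(k)=x$, then $g=xh$ with $|g|=k+|h|$. Summing over $h$ gives
\begin{equation}\label{boltz}
\Pb(g(k)=x)\le z^k\le\lambda^{-k}.
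\end{equation}
Similarly, if $g(k)^{-1}g(k+j)=x$, then $g=hxh'$ with $|h|=k$ and $|g|=|h|+j+|h'|$. Summing over $h$ and $h'$ gives
$$\E\,\sharp\{k:g(k)^{-1}g(k+j)=x\}\le Wz^j.$$
For $j=0$ and $x=1$ this reads $m\le W$. So Lemma \ref{counting} applies with $M=W$ and $\alpha_j=\lambda^{-j}$, and yields
\begin{equation}\label{EN}
\E N(g)\le\delta^{-p}m+\epsilon(\delta)W,\qquad \epsilon(\delta)=C\sum_{j>\eta/8\delta}j^p\lambda_0^{-j/p}.
\end{equation}
Note that $\epsilon(\delta)\to0$ as $\delta\to0$.

\emph{Step 2: concatenation.} By \eqref{boltz}, Lemma \ref{quiet} applies to the geodesic of $g$ with $A=1$. Apply Lemma \ref{maxprinciple} to $X=\{V>\theta/32\}$. We obtain points $x_\pm$ with $V(x_\pm)\le\theta/32$ and $u(x_+)-u(x_-)\ge\theta$, and the element $f=x_-^{-1}x_+$ has $|f|\le C$.

Let $a$ and $b$ be independent copies of $g$, and put $w=a^{-1}fb$. By Markov's inequality, each of the events
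$$|u(x_-a)-u(x_-)|\ge\theta/4,\qquad |u(x_+b)-u(x_+)|\ge\theta/4$$
has probability at most $1/8$. Since $x_-aw=x_+b$ and $\theta/2=3\eta$, we conclude that
\begin{equation}\label{junction}
\Pb\big(x_-a\in D_{3\eta}(w)\big)\ge3/4.
\end{equation}

Call $(a,b)$ \emph{good} if $x_-a\in D_{3\eta}(w)$ and $N(a)+N(b)\le8\E N(g)$. A pair is good with probability at least $1/2$. If $w$ comes from a good pair, then \eqref{Nbasic} gives
$$\sharp D_{3\eta}(w)\le T:=8\E N(g)+N(f).$$
The pair is determined by $w$ and the point $x_-a\in D_{3\eta}(w)$. So each $w$ comes from at most $T$ good pairs. As $|w|\le|a|+|b|+|f|$, we obtain
$$\tfrac12W^2\le\sum_{(a,b)\text{ good}}z^{|a|+|b|}\le z^{-|f|}\,T\,W\le(2d)^{|f|}\,T\,W.$$
Thus $W\le C_2(\E N(g)+1)$, for a constant $C_2$ that does not involve $\delta$.

\emph{Step 3: conclusion.} Choose $\delta\le\eta/4$ with $C_2\epsilon(\delta)\le1/2$. By \eqref{EN},
$$W\le C_2(\delta^{-p}+1)m+W/2.$$
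Since $W$ is finite, this proves the proposition.
\end{proof}

We now deduce assertion (1) of the Main Theorem.

\begin{thm}\label{PEG}
There is a constant $C_0\ge1$ such that $\sigma_n\le C_0\lambda^n$ for all $n\ge0$.
\end{thm}
\begin{proof}
Put $F(z)=zW(z)$. Proposition \ref{diffineq} says that $(-1/F)'\ge1/(C_1z^2)$. Integrating from $z$ to $1/\lambda$, where $F$ tends to infinity, we get
$$W(z)\le\frac{C_1}{1-\lambda z}\qquad\text{for }\ \frac1{2\lambda}\le z<\frac1\lambda.$$
Put $\bar\sigma_k=\sigma_k\lambda^{-k}$ and take $\lambda z=(n+1)/(n+2)$. Then $(\lambda z)^k\ge1/e$ for $k\le n$, so
$$\sum_{k=0}^n\bar\sigma_k\le eC_1(n+2)\le6C_1(n+1).$$
Hence fewer than half of the indices $k\in\{0,\dots,n\}$ have $\bar\sigma_k>12C_1$. For some $k$, both $\bar\sigma_k$ and $\bar\sigma_{n-k}$ are therefore at most $12C_1$. By submultiplicativity, $\bar\sigma_n\le(12C_1)^2$.
\end{proof}

The following consequence will be used in the next two sections.

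\begin{cor}\label{gibbs}
Let $g$ be uniformly distributed on $\Sigma_n$.
\begin{enumerate}
\item For $0\le i\le i+j\le n$, the law of $g(i)^{-1}g(i+j)$ has atoms at most $C_0^2\lambda^{-j}$.
\item Cut the geodesic of $g$ at prescribed positions into $r$ pieces. The joint law of the resulting $r$ group elements is at most $C_0^r$ times the product of the uniform measures on the corresponding spheres.
\end{enumerate}
\end{cor}
\begin{proof}
In (1), each value has probability at most $\sigma_i\sigma_{n-i-j}/\sigma_n$. In (2), if the pieces have lengths $l_1,\dots,l_r$, each tuple has probability at most $1/\sigma_n\le\lambda^{-n}\le C_0^r/(\sigma_{l_1}\cdots\sigma_{l_r})$.
\end{proof}

\section{Lower bound on conjugacy classes}\label{lower}

Throughout this section $n$ is large and $b$ is uniformly distributed on $\Sigma_n$.

\subsection{A random periodic path}

By Corollary \ref{gibbs}, Lemma \ref{quiet} applies both to the geodesic $(b(k))_k$ and to the reversed geodesic $(b^{-1}b(n-k))_k$. Let $V^+$ and $V^-$ be the two resulting functions. By Lemma \ref{maxprinciple}, there are points $x_\pm$ such that
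$$V^+(x_+)\le\theta/64,\qquad V^-(x_-)\le\theta/64,\qquad u(x_+)-u(x_-)\ge\theta,$$
and such that $f=x_-^{-1}x_+$ has length $r$ with $1\le r\le C$.

Put $g=fb$ and $\nu=n+r$. Let $(\gamma_i)_{i\in\mathbb Z}$ be the path with $\gamma_0=1$ that reads the geodesic word of $f$, then that of $b$, and repeats periodically. Thus $\gamma_{i+\nu}=g\gamma_i$, and for $0\le k\le n$,
$$x_-\gamma_{r+k}=x_+b(k),\qquad x_-\gamma_{-k}=x_-b^{-1}b(n-k).$$
We call the intervals $[k\nu,k\nu+r]$, on which the path reads $f$, the \emph{markers}.

Let $I=\mathbb Z\setminus\{1,\dots,r-1\}$. For $T\ge-1$, let $\mathcal E_T$ be the event
$$\sum_{i\in I,\ |i|\le T}\phi(x_-\gamma_i)\le\theta/4.$$
On this event,
\begin{equation}\label{jump}
u(x_-\gamma_{i'})-u(x_-\gamma_i)\ge3\eta\qquad\text{for }-T-1\le i\le0\ \text{ and }\ r\le i'\le T+1.
\end{equation}

\begin{lem}\label{atoms}
Let $i<i'$ and suppose that $j=i'-i\le T+1$. Then, for every $w\in G$,
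$$\Pb\big(\mathcal E_T,\ \gamma_i^{-1}\gamma_{i'}=w\big)\le Cj^{2p}\lambda^{-\min\{n,\,j/2\}}.$$
\end{lem}
\begin{proof}
We may assume that $|w|\le j$, so that $N(w)\le Cj^p$. Suppose that the event occurs and that $[i,i']$ contains the marker $[k\nu,k\nu+r]$. The point
$$y_k=x_-\gamma_{k\nu}^{-1}\gamma_i=x_-\gamma_{i-k\nu}$$
satisfies $y_kw=x_-\gamma_{i'-k\nu}$. By \eqref{jump}, it lies in the set $D_\eta(w)$, which does not depend on $b$.

If $[i,i']$ contains two consecutive markers, then $y_ky_{k+1}^{-1}=x_-gx_-^{-1}$. So $b$ has at most $N(w)^2$ possible values, and the probability is at most $N(w)^2\lambda^{-n}$.

Otherwise $[i,i']$ contains at most one marker. If it contains one, cut the interval at the left end of that marker. We now have one or two pieces, and the group element read along each piece has at most $\max\{1,N(w)\}$ possible values. One of the pieces has length at least $j/2$. Apart from at most $2r$ prescribed letters at its ends, it reads a subsegment of the geodesic of $b$ in a prescribed position. By Corollary \ref{gibbs}(1), the probability is at most $Cj^p\lambda^{2r-j/2}$.
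\end{proof}

From now on we fix
$$T=\big\lfloor\lambda^{n/(4p(p+3))}\big\rfloor,\qquad K=\lfloor T/\nu\rfloor.$$
Both numbers are at least $e^{cn}$.

\begin{lem}\label{goodset}
With probability at least $1/2$, the event $\mathcal E_T$ holds and $N(g^K)\le CKn$.
\end{lem}
\begin{proof}
Consider the random variable
$$Z=\sum_{i\in I,\ |i|\le T}1_{\mathcal E_{|i|-1}}\,\phi(x_-\gamma_i).$$
Suppose that $\mathcal E_T$ fails, and let $T'$ be the least index for which $\mathcal E_{T'}$ fails. All indicators with $|i|\le T'$ equal $1$, so $Z>\theta/4$.

The terms with $-n\le i\le0$ or $r\le i\le\nu$ have total expectation at most $V^-(x_-)+V^+(x_+)\le\theta/32$. Every other term has $|i|>n$. For such a term, apply Lemma \ref{atoms} to the interval between $0$ and $i$ and the event $\mathcal E_{|i|-1}$. By \eqref{holder}, the term has expectation at most $CT^2\lambda^{-n/2p}$. For large $n$ we obtain
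$$\E Z\le\theta/32+CT^3\lambda^{-n/2p}\le\theta/16.$$
Hence $\Pb(\mathcal E_T)\ge3/4$.

Next, apply Lemma \ref{counting} to the path $(\gamma_0,\dots,\gamma_{K\nu})$ and the event $\mathcal E_T$, with $\delta=\eta/4$ and $M=K\nu+1$. By Lemma \ref{atoms}, we can take $\alpha_j=Cj^{2p}\lambda^{-\min\{n,j/2\}}$ for $j\le T$, and $\alpha_j=0$ for $j>T$. Then
$$\sum_jj^p\alpha_j^{1/p}\le C\sum_{j\ge1}j^{p+2}\lambda^{-j/2p}+CT^{p+3}\lambda^{-n/p}\le C.$$
So $\E[1_{\mathcal E_T}N(g^K)]\le CKn$, and the lemma follows from Markov's inequality.
\end{proof}

\subsection{Counting conjugates}

Let $\mathcal A$ be the set of elements $g=fb$ for which the conclusion of Lemma \ref{goodset} holds. Then $\mathcal A\subset B_{n+r}$ and $\sharp\mathcal A\ge\lambda^n/2$.

\begin{lem}\label{fewconj}
Let $g\in\mathcal A$. There are at most $Cn$ elements $h\in\mathcal A$ such that $g=tht^{-1}$ for some $t$ with $|t|\le\eta(K/4)^{1/p}$.
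\end{lem}
\begin{proof}
Let $h$ and $t$ be as in the statement. By \eqref{Nbasic}, $N(t^{-1})\le K/4$. Put $y_i=x_-h^{-i}$ for $0\le i<K$.

Apply \eqref{jump} to the periodic path of $h$. It shows that $u(x_-h^j)\ne u(x_-)$ for $1\le j\le K$, so the points $y_i$ are distinct. It also shows that
$$u(y_ih^K)-u(y_i)\ge3\eta.$$
For at least $K/2$ indices $i$, neither $y_i$ nor $y_ih^K$ lies in $D_\eta(t^{-1})$. For such an index put $q=y_it^{-1}$. Then $qg^K=y_ih^Kt^{-1}$, so $u(qg^K)-u(q)\ge\eta$. That is, $q\in D_\eta(g^K)$.

Thus $h$ gives at least $K/2$ points of $D_\eta(g^K)$. Each of them satisfies
$$qgq^{-1}=y_ihy_i^{-1}=x_-hx_-^{-1},$$
so different elements $h$ give disjoint sets of points. The number of elements $h$ is therefore at most $2N(g^K)/K\le Cn$.
\end{proof}

\begin{proof}[Proof of assertion (3) of the Main Theorem]
For large $n$ we have $\eta(K/4)^{1/p}\ge e^{cn}$. By Lemma \ref{fewconj}, a greedy choice gives at least $c\lambda^n/n$ elements of $\mathcal A$, no two of which are conjugate by an element of length at most $e^{cn}$. These elements lie in $B_{n+C}$. Replacing $n$ by $n-C$ and decreasing $c$ proves the assertion for large $n$. For the remaining $n$ it is trivial once $c$ is small enough.
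\end{proof}

\section{Upper bound on conjugacy classes: end of the proof of Main Theorem}\label{upper}

\subsection{Most elements have many separating points}

\begin{lem}\label{many}
For $0<\epsilon<1$ and $M\ge1$, there is $\ell$ with $1\le\ell\le C(\epsilon,M)$ such that
$$\sharp\{g\in\Sigma_\ell:N(g)\le M\}<\epsilon\sigma_\ell.$$
\end{lem}
\begin{proof}
Put $A_l=\{g\in\Sigma_l:N(g)\le M\}$, and note that $A_0=\Sigma_0$. Suppose that $\sharp A_l\ge\epsilon\sigma_l$ for all $l\le R$. It suffices to bound $R$.

Choose $l$ uniformly in $\{0,\dots,R\}$, and then choose $a\in A_l$ and $b\in A_{R-l}$ uniformly and independently. The elements $a$ and $b$ have the same law. By Corollary \ref{gibbs}(1), their geodesics satisfy the hypothesis of Lemma \ref{quiet} with $A=C_0^2/\epsilon$. The argument for \eqref{junction} used only a union bound. It therefore provides $x_-$ and $f$, with $|f|\le C(\epsilon)$, such that
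$$\Pb\big(x_-a\in D_{3\eta}(a^{-1}fb)\big)\ge3/4.$$
Each pair $(a,b)$ has probability at most $1/((R+1)\epsilon^2\lambda^R)$. So at least $\frac34(R+1)\epsilon^2\lambda^R$ pairs belong to this event.

On the other hand, $a^{-1}fb$ lies in $B_{R+|f|}$. By \eqref{Nbasic}, each element of this ball comes from at most $2M+N(f)$ such pairs. By Theorem \ref{PEG}, the number of pairs is at most $C(\epsilon,M)\lambda^R$. Comparing the two counts bounds $R$.
\end{proof}

\subsection{Commuting pairs}

Let $V_m$ be the function of Lemma \ref{quiet} for the geodesic of a uniform element $h\in\Sigma_m$. By Corollary \ref{gibbs}(1), $\|V_m\|_{2p}\le C$ for all $m$. For fixed $v$ we have $\E|u(vh)-u(v)|\le V_m(v)$. Hence, if $v$ is a random point independent of $h$ whose law has atoms at most $\alpha$, then \eqref{holder} gives
\begin{equation}\label{spread}
\E|u(vh)-u(v)|\le C\alpha^{1/2p}.
\end{equation}
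The same bounds hold for $h^{-1}$, which is also uniform on $\Sigma_m$.

\begin{prop}\label{commute}
Let $1\le j\le l$, and let $x\in\Sigma_j$ and $y\in\Sigma_l$ be uniform and independent. Then
$$\Pb(xy=yx)\le Ce^{-c\sqrt j}.$$
\end{prop}
\begin{proof}
Put $\epsilon=1/(3eC_0^3)$. Choose a constant $M\ge1$ such that $\sharp\{V_m>\epsilon\eta/8\}\le M/2$ for all $m$. Let $\ell$ be given by Lemma \ref{many}, and put $L=\lfloor\sqrt j\rfloor$.

A \emph{witness} for a triple $(h_-,h_0,h_+)\in\Sigma_L\times\Sigma_\ell\times\Sigma_L$ is a point $v\in D_\eta(h_0)$ such that
\begin{equation}\label{witness}
|u(vh_-^{-1})-u(v)|\le\eta/8,\qquad |u(vh_0h_+)-u(vh_0)|\le\eta/8.
\end{equation}
If $N(h_0)>M$, then some $v\in D_\eta(h_0)$ has both $V_L(v)\le\epsilon\eta/8$ and $V_L(vh_0)\le\epsilon\eta/8$. For this $v$, each inequality in \eqref{witness} fails with probability at most $\epsilon$. So a uniform triple has no witness with probability at most $3\epsilon$.

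Cut the geodesic of $x$ into $m=\lfloor j/(2L+\ell)\rfloor$ consecutive triples and a remainder. By Corollary \ref{gibbs}(2), the probability that none of these triples has a witness is at most
$$C_0^{3m+1}(3\epsilon)^m=C_0e^{-m}.$$

Now fix one of the $m$ positions and write $x=x'h_-h_0h_+x''$ accordingly. We bound the probability that this triple has a witness and $xy=yx$. At the cost of a factor $C_0^5$, we may assume that the five pieces are uniform and independent. Condition on $h_0$, and fix one of the at most $(\ell/\eta)^p$ points $v\in D_\eta(h_0)$. Put
$$v_-=vh_-^{-1},\qquad v_+=vh_0h_+,\qquad q=v_-x'^{-1},$$
so that $qx=v_+x''$. Consider the five increments
\begin{gather*}
u(q)-u(v_-),\qquad u(qy)-u(q),\qquad u(qx)-u(v_+),\qquad u(qxy)-u(qx),\\
u(qyx)-u(qy).
\end{gather*}
Suppose that $v$ is a witness and that all five have absolute value at most $\eta/8$. Then $u(qxy)$ is within $3\eta/8$ of $u(vh_0)$, and $u(qyx)$ is within $4\eta/8$ of $u(v)$. As $v\in D_\eta(h_0)$, this forces $xy\ne yx$.

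The first four increments start at $v_-$, $q$, $v_+$ and $qx$, and take the steps $x'^{-1}$, $y$, $x''$ and $y$ respectively. In each case the starting point is independent of the step. Its law has atoms at most $\lambda^{-L}$, because of the factor $h_-^{-1}$ or $h_+$. By \eqref{spread}, these increments have expected absolute value at most $C\lambda^{-L/2p}$. For the fifth increment, condition on everything except $y$. By \eqref{holder} and \eqref{lip}, its expected absolute value is at most $j\lambda^{-l/p}\le j\lambda^{-j/p}$.

Applying Markov's inequality and summing over $v$ and over the $m$ positions, we get
$$\Pb(xy=yx)\le C_0e^{-m}+Cm\big(\lambda^{-L/2p}+j\lambda^{-j/p}\big).$$
Since $c\sqrt j-1\le m\le j$, the proposition follows.
\end{proof}

\begin{proof}[Proof of assertion (2) of the Main Theorem]
Let $c_n$ be the number of conjugacy classes whose shortest elements have length exactly $n\ge1$. For each such class, fix a word of length $n$ representing one of its elements. All $n$ cyclic shifts of this word are geodesic.

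Given a class and an index $k\in\{0,\dots,n-1\}$, let $k'\le k$ be the first index whose shift represents the same element as the $k$-th shift. Split the $k'$-th shift after $k-k'$ letters. This gives elements $x$ and $y$ with $|x|=k-k'$ and $|x|+|y|=n$. The $k'$-th shift represents $xy$ and the $k$-th shift represents $yx$, so $xy=yx$.

The pair $(x,y)$ determines the element $xy$. It therefore determines the class, then the index $k'$, and finally $k=k'+|x|$. By Theorem \ref{PEG} and Proposition \ref{commute},
\begin{align*}
nc_n&\le\sum_{j=0}^{n-1}\sharp\{(x,y)\in\Sigma_j\times\Sigma_{n-j}:xy=yx\}\\
&\le C\lambda^n\sum_{j=0}^{n-1}e^{-c\sqrt{\min\{j,\,n-j\}}}\le C\lambda^n.
\end{align*}
Since $\lambda\ge\lambda_0>1$, summing over lengths gives $\sharp\mathcal C(n)\le C\lambda^n/n$.
\end{proof}

Assertions (1), (2) and (3) are now proved, with constants depending only on the data of Convention \ref{data}. Lemma \ref{uniform} then gives the last sentence of the Main Theorem.

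\section{Applications}\label{apps}

\subsection{Quasi-isometries and locality}

Corollary \ref{QI} follows from assertion (1), because the non-vanishing of $\overline H^1_{(2)}(G)$ is a quasi-isometry invariant; see \cite[\S2.1]{Go} for references.

\begin{proof}[Proof of Theorem \ref{locality}]
Apply the Main Theorem with $d=2k$. The spheres of radius $n$ in $G$ and $G'$ have the same size $\sigma_n$. So $\lambda^n\le\sigma_n\le C\lambda'^n$, and the same holds with $\lambda$ and $\lambda'$ exchanged. Taking logarithms gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deficiency}]
A group with a presentation of deficiency at least $2$ has $\beta_1^{(2)}(G)\ge1$, by the Morse inequality for $\ell^2$-Betti numbers \cite[Theorem 7.25]{Lu}. The Main Theorem with $d=2k$ and $\beta=1$ gives the first claim. If there is no relation of length at most $2n$, then
$$(2k-1)^n\le\sigma_n\le C_k\lambda^n,$$
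which is the second claim.
\end{proof}

\subsection{Transcendental growth series}

\begin{proof}[Proof of Corollary \ref{prime}]
For large $n$ we have $\CL(n)\le e^{cn}$. The elements given by assertion (3) then lie in distinct conjugacy classes. Together with assertions (1) and (2), this proves \eqref{formulae}.

Transcendence follows as in \cite{AC,GY}. The conjugacy growth series equals $(1-z)\sum_n\sharp\mathcal C(n)z^n$. Suppose that it is algebraic. By \cite[Theorem D]{Fl},
$$\sharp\mathcal C(n)=\rho^nn^s\Big(\sum_iC_i\omega_i^n+o(1)\Big),$$
where $\rho>0$, the sum is a non-zero finite combination with distinct $\omega_i$ of modulus $1$, and $s$ is a rational number that is not a negative integer. The sum is bounded and does not tend to $0$. Comparison with $\lambda^n/n$ therefore forces $\rho=\lambda$ and $s=-1$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} Y. Antol\'in and L. Ciobanu, \emph{Formal conjugacy growth in acylindrically hyperbolic groups}, Int. Math. Res. Not. (2017).

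\bibitem{BE} L. Bartholdi and A. Erschler, \emph{Ordering the space of finitely generated groups}, Ann. Inst. Fourier \textbf{65} (2015).

\bibitem{BV} M. E. B. Bekka and A. Valette, \emph{Group cohomology, harmonic functions and the first $L^2$-Betti number}, Potential Anal. \textbf{6} (1997).

\bibitem{BP} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. \textbf{558} (2003).

\bibitem{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. \textbf{159} (1993).

\bibitem{CK1} M. Coornaert and G. Knieper, \emph{Growth of conjugacy classes in Gromov hyperbolic groups}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem{CK2} M. Coornaert and G. Knieper, \emph{An upper bound for the growth of conjugacy classes in torsion-free word hyperbolic groups}, Internat. J. Algebra Comput. \textbf{14} (2004).

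\bibitem{DY1} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem{DY2} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.

\bibitem{Fl} P. Flajolet, \emph{Analytic models and ambiguity of context-free languages}, Theoret. Comput. Sci. \textbf{49} (1987).

\bibitem{FS} K. Fujiwara and Z. Sela, \emph{The rates of growth in a hyperbolic group}, Invent. Math. \textbf{233} (2023).

\bibitem{GY} I. Gekhtman and W. Yang, \emph{Counting conjugacy classes in groups with contracting elements}, J. Topol. \textbf{15} (2022); arXiv:1810.02969.

\bibitem{Go} A. Gournay, \emph{Boundary values, random walks and $\ell^p$-cohomology in degree one}, Groups Geom. Dyn. \textbf{9} (2015); arXiv:1303.4091.

\bibitem{Hu} T. Hutchcroft, \emph{Self-avoiding walk on nonunimodular transitive graphs}, Ann. Probab. \textbf{47} (2019).

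\bibitem{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{LO} W. L\"uck and D. Osin, \emph{Approximating the first $L^2$-Betti number of residually finite groups}, J. Topol. Anal. \textbf{3} (2011).

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{LPV} R. Lyons, M. Pichot and S. Vassout, \emph{Uniform non-amenability, cost, and the first $\ell^2$-Betti number}, Groups Geom. Dyn. \textbf{2} (2008); arXiv:0711.0393.

\bibitem{MS} N. Madras and G. Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, 1993.

\bibitem{Ol} Y. Ollivier, \emph{Growth exponent of generic groups}, Comment. Math. Helv. \textbf{81} (2006).

\bibitem{Os} D. Osin, \emph{Small cancellations over relatively hyperbolic groups and embedding theorems}, Ann. of Math. \textbf{172} (2010).

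\bibitem{OT} D. Osin and A. Thom, \emph{Normal generation and $\ell^2$-Betti numbers of groups}, Math. Ann. \textbf{355} (2013).

\bibitem{Pu} M. Puls, \emph{The first $L^p$-cohomology of some finitely generated groups and $p$-harmonic functions}, J. Funct. Anal. \textbf{237} (2006); arXiv:math/0509170.

\bibitem{Ya} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).

\bibitem{Yu} T. Yukita, \emph{On the continuity of the growth rate on the space of Coxeter systems}, arXiv:2011.09953.

\end{thebibliography}

\end{document}
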